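\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\rest}{{\restriction}}
\newcommand{\cp}{{\rm crit}}
\newcommand{\lh}{{\rm lh}}
\newcommand{\rge}{{\rm rge}}
\newcommand{\cop}{{\sf cop}}
\newcommand{\HOD}{{\rm HOD}}
\newcommand{\ADp}{{\sf AD^+}}
\newcommand{\LEC}{{\sf LEC}}
\newcommand{\HPC}{{\sf HPC}}
\newcommand{\NLE}{{\sf NLE}}
\newcommand{\ZFC}{{\sf ZFC}}
\def\P{\mathcal{P}}\def\Q{\mathcal{Q}}\def\R{\mathcal{R}}
\def\K{\mathcal{K}}\def\M{\mathcal{M}}\def\F{\mathcal{F}}
\def\I{\mathcal{I}}\def\S{\mathcal{S}}\def\T{\mathcal{T}}
\def\U{\mathcal{U}}\def\V{\mathcal{V}}\def\W{\mathcal{W}}
\def\X{\mathcal{X}}\def\A{\mathcal{A}}
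\def\a{\alpha}\def\b{\beta}\def\d{\delta}\def\k{\kappa}\def\l{\lambda}

\begin{document}

\title{Mouse pair capturing below a subcompact cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sargsyan showed that, below a superstrong cardinal, $L[\vec E]$-capturing follows from ${\sf AD}_{\bR}$, the existence of backgrounds with Woodin limits of Woodin cardinals, and two principles about generic generators, ${\sf Direct\ Limit\ Independence}$ and ${\sf Bounded\ Direct\ Limits}$. We remove both principles and the hypothesis on backgrounds, weaken ${\sf AD}_{\bR}$ to $\ADp$, and replace ``superstrong'' by ``subcompact''. Thus $\ADp$ implies ${\sf Hod\ Pair\ Capturing}$ and ${\sf Mouse\ Capturing}$ unless there is an iterable mouse with a subcompact cardinal. In particular, the Mouse Set Conjecture holds.
\end{abstract}

\maketitle

The fine structural analysis of a model of determinacy begins by reducing its sets of reals to iteration strategies. The theory of mouse pairs developed in \cite{SteelCom} gives a precise form to the assertion that this can always be done.

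\begin{definition}
Assume $\ADp$. \textbf{$L[\vec E]$-capturing} ($\LEC$) says that every Suslin, co-Suslin set of reals is definable from parameters over $(HC,\in,\Lambda)$ for some pure extender pair $(\P,\Lambda)$. \textbf{Hod Pair Capturing} ($\HPC$) is the same statement for least branch hod pairs.
\end{definition}

Steel conjectured that both statements follow from $\ADp$ and $\NLE$, the assumption that no iterable mouse has a long extender (\cite[Chapter 1.7]{SteelCom}).\\

\textbf{Earlier work}\\

Capturing statements of this kind were proved below ${\sf AD}_{\bR}+$``$\Theta$ is regular'' by Sargsyan \cite{HMMSC}, and in the minimal model of the Largest Suslin Axiom by Sargsyan and Trang \cite{LSA}. A proof below a Woodin limit of Woodin cardinals is announced in \cite{GG}. Recent work on Nairian models \cite{BLS,GS} still carries $\HPC$ as a hypothesis. The result closest to ours is the following conditional theorem.

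\begin{theorem}[Sargsyan, {\cite[Theorem 6.3]{GG}}]\label{old}
Assume ${\sf AD}_{\bR}+V=L(\wp(\bR))$. Suppose every set of reals is captured by a background whose Woodin cardinal is a limit of Woodin cardinals. Suppose the pointclass generated by the pure extender pairs satisfies ${\sf Direct\ Limit\ Independence}$ and ${\sf Bounded\ Direct\ Limits}$. If $\LEC$ fails, then there is a mouse with a superstrong cardinal.
\end{theorem}

In \cite{GG} this is stated under $\NLE$. The proof ends by producing a superstrong cardinal, which is counted there as a failure of $\NLE$.\\

\textbf{The goal of the paper}\\

Recall that $\l$ is \emph{subcompact} in a premouse $\Q$ if the following holds in $\Q$: for every $B\subseteq\l^+$ there are $\k<\l$, $\bar B\subseteq\k^+$ and an elementary map $(\Q|\k^+,\bar B)\to(\Q|\l^+,B)$ with critical point $\k$. We also require that $\l^{++}$ exists in $\Q$. Such a $\l$ is a limit of superstrong cardinals.

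\begin{theorem}\label{main}
Assume $\ADp$. If $\LEC$ fails, then there is a pure extender pair $(\Q,\Lambda)$ such that $\Q$ has a subcompact cardinal.
\end{theorem}

Combining this with the consequences of $\LEC$ listed in \cite[Chapter 1.7]{SteelCom} gives the next corollary. It includes the Mouse Set Conjecture, which asks for ${\sf Mouse\ Capturing}$ when no iterable mouse has a superstrong cardinal.

\begin{corollary}
Assume $\ADp$ and that no pure extender pair has a subcompact cardinal. Then $\HPC$ and ${\sf Mouse\ Capturing}$ hold. If in addition ${\sf AD}_{\bR}+V=L(\wp(\bR))$ holds, then $\HOD\cap V_\Theta$ is the universe of a least branch premouse, and so satisfies ${\sf GCH}$.
\end{corollary}

Theorem \ref{main} leaves Steel's conjecture open between a subcompact cardinal and a long extender; see Section \ref{remarks}.\\

\textbf{The method}\\

As in \cite{GG}, we follow the idea of Steel and Woodin that a backgrounded construction $\K$ must reach a superstrong cardinal if its powerset operation is simple. We do not use generic generators. If $\LEC$ fails, then all mouse limits can be coded into iterates of one countable model $N_0$, chosen before $\K$. Since $\K$ embeds into its mouse limit, it can be coded into an iterate of $N_0$. Section \ref{powerset} shows that such a coding computes the powerset operation of $\K$.

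The difficulty is to find background extenders that cohere with the coding. For this we pass to a direct limit of backgrounds, cut at the $\Theta$ of a small model $D$ of determinacy (Section \ref{tree}). We show that the coding can be carried out inside $D$ (Section \ref{coding}). Woodin's measures in $D$ then supply the extenders (Section \ref{large}).

Several ingredients are borrowed. The direct limit uses Schlutzenberg's inflations \cite{Stacks}. Lemma \ref{values} is modeled on the fact that $\HOD^{L(\bR)}$ contains a fragment of its own iteration strategy \cite{SW}. Lemma \ref{local} adapts an observation about normal trees used in \cite{JSS}. The naming of ordinals by forcing conditions in Lemma \ref{names} goes back to Hjorth \cite{Hjorth}. The use of the stack of mice in Section \ref{large} follows \cite{JSSS} and \cite{ESC}.

\section{Backgrounds and inflations}

Premice, pure extender pairs and backgrounded constructions are those of \cite{SteelCom}; in particular, we use Jensen indexing. We first list what we need from determinacy. Clauses 1--3 are due to Woodin.

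\begin{theorem}\label{adfacts}
Assume $\ADp$.
\begin{enumerate}
\item (\cite[Theorem 1]{ST}) Suppose $V=L(\wp(\bR))$. A true $\Sigma_1$ statement about $\bR$ and a Suslin, co-Suslin set has a witness in a transitive set that is coded by a Suslin, co-Suslin set.
\item (See \cite{CK}) Suppose $V=L(Z,\bR)$, where $Z$ is a set of ordinals. Every $OD_Z$ set of reals has an $OD_Z$ $\infty$-Borel code. Hence for every real $x$, the reals of $\HOD_{Z,x}$ belong to $\HOD_Z[x]$.
\item (\cite[Sections 4.3 and 5.1]{KW}) Suppose $V=L(Z,\bR)$ and $Y\subseteq\Theta$. There is $\k<\Theta$ such that for every $\l<\Theta$ there is a normal measure on $\k$ whose ultrapower map $j$, formed using all functions, satisfies $j(\k)>\l$ and $j(Y\cap\k)\cap\l=Y\cap\l$.\footnote{These are the measures constructed in the proof that $\Theta$ is Woodin in $\HOD$. \L o\'s's theorem holds for $j$ on every wellorderable structure.}
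\item (\cite{HK}) If $\l$ is below a Suslin cardinal, then $\wp_{\omega_1}(\l)$ carries a normal fine measure.
\end{enumerate}
\end{theorem}

An extender $E$ is \emph{nice} if its length equals its strength, is inaccessible but not measurable, and is below $i_E(\cp(E))$. Our iteration trees on coarse models use nice extenders and are normal: lengths increase, and $E_\a$ is applied to $M_\b$ for the least $\b$ with $\cp(E_\a)<\lh(E_\b)$. The common part of $\T$ is $\cop(\T)$.

Let $w$ be a wellorder of some $V_\d$ and $\F\subseteq V_\d$ a set of nice extenders. The pair $(w,\F)$ is \emph{coherent} if for each $E\in\F$, $i_E(w)$ and $i_E(\F)$ agree with $w$ and $\F$ on $V_{\lh(E)+1}^{Ult(V,E)}$. The \emph{$(w,\F)$-construction} is the maximal pure extender construction with certificates from $\F$. At a limit stage, where it has produced a passive $\M$, it adds an extender $F$ whenever $(\M,F)$ is a premouse and there is $E\in\F$ such that $E\rest\l(F)\cap\M=F$ and $E$ is longer than $\l(F)$ and than all earlier certificates.

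Call a pure extender pair $(\P,\Lambda)$ \emph{plain} if $\P$ is a countable passive premouse of degree $0$ satisfying $\ZFC$.

\begin{theorem}[Woodin, Steel; {\cite[Chapters 4, 7--9]{SteelCom}}, {\cite[Section 10]{DMATM}}]\label{backgrounds}
Assume $\ADp$. Let $B$ be Suslin, co-Suslin and let $y\in\bR$. There is a tuple $(N,\d,w,\Sigma)$, which we call a \textbf{$B$-background containing $y$}, with the following properties.
\begin{enumerate}
\item $N$ is a countable transitive model of $\ZFC$, $y\in N$, $\d$ is Woodin in $N$, and $w\in N$ is a wellorder of $V_\d^N$ refining rank. $\Sigma$ is a strategy for countable stacks of trees on $N$ below $\d$. It has strong hull condensation and normalizes well.
\item There is a tree $U\in N$ such that $p[i(U)]\cap M[g]=B\cap M[g]$ whenever $i:N\to M$ is a $\Sigma$-iteration map and $g\subseteq Coll(\omega,i(\d))$ is $M$-generic.
\item In every $\Sigma$-iterate, the construction given by any coherent pair is good: its levels are solid and satisfy condensation, and the next extender is unique. Each level, with its induced strategy, is a pure extender pair.
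\item Suppose $(\P,\Lambda)$ is plain, and $y$ codes $\P$ and a Wadge reduction of $Code(\Lambda)$ to $B$. Then $(\P,\Lambda)$ iterates without dropping to a level $(\R,\Omega)$ of the construction of $N$ given by a maximal coherent pair, and it iterates strictly past all earlier levels. The trees involved are formed by iterating away least disagreements.
\end{enumerate}
Moreover, the mouse order prewellorders the plain pairs, equivalent pairs have a common iterate, and the nondropping iterates of a plain pair have a direct limit $\M_\infty(\P,\Lambda)$.
\end{theorem}

We recall how the induced strategy of a level $\K$ is defined (\cite[Chapter 4.8]{SteelCom}). A tree $\T$ on $\K$ has a \emph{lift} $\U$, a tree on the background with the same tree order, and $\T$ is by the induced strategy when $\U$ is by the background strategy. There are maps $\psi_\a$ from $\M^\T_\a$ into a level of the construction of $M^\U_\a$, no later than $i^\U_{0,\a}(\K)$, such that:
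\begin{enumerate}
\item[(L1)] that level is $i^\U_{0,\a}(\K)$ if and only if $[0,\a]_\T$ does not drop, and then $\psi_\a\circ i^\T_{0,\a}=i^\U_{0,\a}\rest\K$;
\item[(L2)] $\psi_\a(\cp(E^\T_\xi))=\cp(E^\U_\xi)$ for all $\xi<\a$.
\end{enumerate}

It is convenient to have at most one background extender of each length.

\begin{lemma}[$\ZFC$]\label{sparse}
Let $w$ be a wellorder of $V_\d$ refining rank, and let $\k_0<\d$. There is $\F$, definable over $(V_\d,\in,w)$ from $\k_0$, with the following properties.
\begin{enumerate}
\item $(w,\F)$ is coherent, all critical points in $\F$ are above $\k_0$, and no two members of $\F$ have the same length.
\item Suppose $\l<\d$ is a cardinal with $\l$ many inaccessibles below it. Suppose $E$ is nice, $\k_0<\cp(E)<\l\leq\lh(E)$, and $i_E(w)$ and $i_E(\F)$ agree with $w$ and $\F$ on $V_\l$. Then for every $\eta<\l$, some member of $\F\cap V_\l$ properly extends $E\rest\eta$.
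\end{enumerate}
In particular, if $\d$ is Woodin, then $\F$ witnesses this.
\end{lemma}

\begin{proof}
If $\nu$ is the $(\gamma+1)$st inaccessible and $\gamma$ codes the pair $(\gamma_0,\gamma_1)$, let $r(\nu)$ be the $\gamma_0$th set in $w$. We define $\F$ by recursion on such $\nu$. A \emph{candidate} at $\nu$ is a nice extender $E$ of length $\nu$ extending $r(\nu)$ such that $\cp(E)>\k_0$, $i_E(\F\cap V_{\cp(E)})\cap V_\nu=\F\cap V_\nu$, and $i_E(w)$ agrees with $w$ on $V_{\nu+1}^{Ult(V,E)}$. If there are candidates, we put into $\F$ the $w$-least of those that minimize $(\nu^+)^{Ult(V,E)}$.

For this $E$, a candidate at $\nu$ in the sense of $Ult(V,E)$ would be a candidate in $V$ whose ultrapower has a smaller $\nu^+$. So $i_E(\F)$ has no member of length $\nu$, and clause 1 follows.

For clause 2, pick $\nu\in(\eta,\l)$ with $r(\nu)=E\rest\eta$. Since $\nu$ is definable from a smaller ordinal, the factor map $Ult(V,E\rest\nu)\to Ult(V,E)$ is the identity on $\nu+1$. So $E\rest\nu$ is a candidate at $\nu$.
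\end{proof}

For the rest of this section, fix a background $N$ with strategy $\Sigma$, and $\F\in N$ as in Lemma \ref{sparse}. Let $\I$ be the set of countable trees on $N$ that are by $\Sigma$, use extenders from the images of $\F$, and have a last model. The last model of $\S\in\I$ is $M^\S$.

\begin{definition}[\cite{Stacks}]\label{inflation}
A tree $\X$ on $N$ is an \textbf{inflation} of $\S\in\I$ if the following recursion can be carried out. It defines nodes $f(\a)$ of $\S$ and elementary maps $p_\a:M^\S_{f(\a)}\to M^\X_\a$ such that for $\b\leq_\X\a$,
\[ f(\b)\leq_\S f(\a)\quad\text{and}\quad p_\a\circ i^\S_{f(\b),f(\a)}=i^\X_{\b,\a}\circ p_\b. \]
Start with $f(0)=0$ and $p_0=id$. If $f(\a)$ is not the last node of $\S$, then $p_\a(E^\S_{f(\a)})$ is \textbf{pending} at $\a$, and $E^\X_\a$ must be no longer than it. Let $\b$ be the $\X$-predecessor of $\a+1$.
\begin{enumerate}
\item If $E^\X_\a$ is the pending extender, we call it an \textbf{$\S$-copy}. Then $f(\a+1)=f(\a)+1$, the $\S$-predecessor of this node is $f(\b)$, and $p_{\a+1}$ is given by the Shift Lemma.
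\item Otherwise $f(\a+1)=f(\b)$ and $p_{\a+1}=i^\X_{\b,\a+1}\circ p_\b$.
\item For limit $\a$, $f(\a)=\sup_{\gamma<_\X\a}f(\gamma)$, and $p_\a$ is the direct limit map.
\end{enumerate}
We write $\S\leq\X$ if $\X\in\I$ is an inflation of $\S$ and $f$ sends the last node of $\X$ to the last node of $\S$. The last $p_\a$ is then called $\pi_{\S,\X}$.
\end{definition}

\begin{theorem}[Schlutzenberg, {\cite[Sections 4--6, 8, 9]{Stacks}}; for clause 3 also Steel \cite{SteelCom}]\label{inffacts}\
\begin{enumerate}
\item The relation $\leq$ is transitive, and the maps $\pi_{\S,\X}$ commute.
\item Let $\A\subseteq\I$ be countable. Build a tree by $\Sigma$, using at each stage the shortest extender that is pending for some $\S\in\A$. This stops with a tree $\X\in\I$, the \textbf{comparison inflation} of $\A$, such that $\S\leq\X$ for all $\S\in\A$. If $\A$ is directed, then $M^\X$ is the direct limit of the $M^\S$ for $\S\in\A$.\footnote{The last sentence follows from the nodewise commutativity in \cite[Lemma 6.1]{Stacks}. Each extender of $\X$ is an $\S$-copy for all large $\S\in\A$. So by induction on $\a$, the ranges of the maps $p_\a$ increase with $\S$ and cover $M^\X_\a$.}
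\item Let $\U$ be a countable tree on $M^\S$ by $\Sigma$ that uses images of $\F$ and has a last model. The embedding normalization $\W=W(\S,\U)$ satisfies $\S\leq\W$, and its map $\sigma:M^\U\to M^\W$ satisfies $\sigma\circ i^\U=\pi_{\S,\W}$.
\end{enumerate}
\end{theorem}

The next lemma lets us invert $\pi_{\S,\X}$ without knowing the last branch of $\X$.

\begin{lemma}\label{local}
Let $\X$ be an inflation of $\S$, let $\gamma<\lh(\X)$, and let $b=p_\gamma(a)$ be an ordinal. Let $\a$ be least such that $\a=\gamma$ or $b<\lh(E^\X_\a)$. Then $p_\a\rest V_{a+1}=p_\gamma\rest V_{a+1}$.
\end{lemma}

\begin{proof}
We use induction on $\gamma$ and may assume $\a<\gamma$. It is enough to find $\b\in[\a,\gamma)$ with $p_\b\rest V_{a+1}=p_\gamma\rest V_{a+1}$.

Suppose $\gamma=\xi+1$, so that $b<\lh(E^\X_\xi)$. If $E^\X_\xi$ is a copy, then $a<\lh(E^\S_{f(\xi)})$, and $\b=\xi$ works by the Shift Lemma. Otherwise let $\b$ be the predecessor of $\gamma$. Since $b\in\rge(i^\X_{\b,\gamma})$ and $b<\lh(E^\X_\xi)$, we have $b<\cp(E^\X_\xi)<\lh(E^\X_\b)$. So $\b$ works.

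Suppose $\gamma$ is a limit. Choose $\b<_\X\gamma$ above $\a$ such that $\cp(i^\X_{\b,\gamma})>b$ and $a=i^\S_{f(\b),f(\gamma)}(a')$ for some $a'$. Then $p_\b(a')=b$. If $i^\S_{f(\b),f(\gamma)}$ had critical point at most $a'$, the copy of its first extender on $(\b,\gamma)_\X$ would have critical point at most $b$. So $a=a'$, and $\b$ works.
\end{proof}

\section{Computing the powerset operation from an iteration tree}\label{powerset}

This section is in $\ZFC$. Its point is that the type of an element of an iterate over an elementary hull is definable inside the hull.

\begin{lemma}\label{types}
Let $\V$ be an iteration tree, of any length, on a countable transitive model $M_0$ of $\ZFC$, with models $M_\a$ and maps $i_{\b,\a}$. Let $\chi$ be a large regular cardinal, and let $X\prec H_\chi$ with $\V\in X$. Then for every $\a\in X\cap\lh(\V)$ and every $x\in M_\a$, there is $t\in X$ such that
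\[ \forall B\in X\cap M_\a\ (x\in B\leftrightarrow B\in t). \]
\end{lemma}

\begin{proof}
We first note:
\begin{enumerate}
\item[($*$)] If $\eta\leq_\V\a$, $d\in M_\eta$ and $B\in M_\a$, then $\{y\in d:i_{\eta,\a}(y)\in B\}\in M_\eta$.
\end{enumerate}
This holds for a single extender, because each of its component measures belongs to the model to which it is applied. It is preserved by compositions and direct limits.

Call $(\a,x)$ \emph{good} if the required $t$ exists. Suppose $(\eta,y)$ is good, and $X$ contains a function $B\mapsto B'$ from $M_\a$ to $M_\eta$ such that $x\in B\leftrightarrow y\in B'$ for all $B\in X\cap M_\a$. Then $(\a,x)$ is good. We use this in an induction on $\a\in X$. The case $\a=0$ is trivial, since $M_0\subseteq X$.

Suppose $\a=\xi+1$, and let $\l=\lh(E_\xi)$. By normality, $x=i_{0,\a}(g)(a)$ for some $g\in M_0$ and $a\in[\l]^{<\omega}$. Put
\[ B'=\{c\in[\l]^{<\omega}:i_{0,\a}(g)(c)\in B\}. \]
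Every subset of $\l$ in $M_\a$ belongs to $Ult(M_\xi,E_\xi)$, so $B'\in M_\xi$. Since $(\xi,a)$ is good, so is $(\a,x)$.

Suppose $\a$ is a limit. Pick $d\in M_0$ with $x\in i_{0,\a}(d)$. If $x=i_{\eta,\a}(y)$ for some $\eta\in X$ with $\eta<_\V\a$, then we use $(\eta,y)$ and $B'=i_{\eta,\a}^{-1}[B]\cap i_{0,\eta}(d)$, which is in $M_\eta$ by ($*$).

For general $x$, let $\b=\sup(X\cap\a)$. The branch $[0,\a)_\V$ belongs to $X$, so its intersection with $X$ is cofinal in $\b$, and $\b\leq_\V\a$. By ($*$),
\[ U=\{B\in M_\b:B\subseteq i_{0,\b}(d)\text{ and }x\in i_{\b,\a}(B)\}\in M_\b. \]
Since $\b$ is a limit, $u=i_{\b,\a}(U)$ is in the range of $i_{\eta,\a}$ for some $\eta\in X$ with $\eta<_\V\a$. So $(\a,u)$ is good by the previous paragraph. Every $B\in X\cap M_\a$ is in the range of $i_{\b,\a}$, and hence $x\in B$ if and only if $B\cap i_{0,\a}(d)\in u$. So $(\a,x)$ is good, by means of $(\a,u)$ and
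\[ B'=\{v\subseteq\wp(i_{0,\a}(d)):B\cap i_{0,\a}(d)\in v\}^{M_\a}.\qedhere \]
\end{proof}

\begin{definition}
A \textbf{representation} of a transitive set $K$ is a triple $(\V,r,e)$ such that $\V$ is an iteration tree on a countable transitive model of $\ZFC$, $\V$ has a last model $M$, $r\in M$, $e:K\to M$, and
\[ \forall a,b\in K\ \big(a\in b\leftrightarrow(e(a),e(b))\in r\big). \]
\end{definition}

\begin{corollary}\label{full}
Suppose $X\prec H_\chi$ contains a representation of $K$, $\theta={\sf Ord}\cap K$, and $X\cap\theta=\k\in\theta$. Then $\wp(\k)\cap K$ is contained in the transitive collapse of $X$.
\end{corollary}

\begin{proof}
Given $Y\in\wp(\k)\cap K$, apply Lemma \ref{types} to $x=e(Y)$ to get $t$. The set
\[ Y^*=\big\{\xi<\theta:\{y:(e(\xi),y)\in r\}\in t\big\} \]
belongs to $X$, and $Y^*\cap\k=Y$.
\end{proof}

\section{A universal iteration tree}\label{tree}

From now on we assume $\ADp$, and we fix a Suslin, co-Suslin set $A$ witnessing that $\LEC$ fails. By Wadge's lemma, $Code(\Lambda)$ is Wadge reducible to $A$ for every pure extender pair $(\P,\Lambda)$. Passing to $L(B,\bR)$ for a suitable $B$, we may assume ${\sf DC}+V=L(\wp(\bR))$.

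By Theorem \ref{adfacts}(1) there is a transitive set $D$, coded by a Suslin, co-Suslin set, such that $\bR\cup\{A\}\subseteq D$ and, for some set of ordinals $Z\in D$,
\[ D\vDash \ADp+{\sf DC}+V=L(Z,\bR)+\text{``$A$ is Suslin, co-Suslin''}. \]
We also arrange that $D$ satisfies the finite fragment of ${\sf ZF}$ used below. Set $\theta=\Theta^D$. Then $\theta$ is regular in $D$ and is below a Suslin cardinal of $V$. By the Coding Lemma, $D$ contains every bounded subset of $\theta$.

Suppose $a$ is a countable transitive set equipped with a wellorder. Let $C_D(a)$ be the countable set of subsets of $a$ that are ordinal definable in $D$ from $Z$ and $a$. If $a$ has height $\eta$, call $a$ \emph{$D$-Woodin} if for every $B\in C_D(a)$, some $\k<\eta$ is ${<}\eta$-$B$-strong as witnessed by extenders in $a$.

By uniformization, there is a function $G:\bR\to\bR$ with Suslin, co-Suslin graph that sends each code for such an $a$ to a code for an enumeration of $C_D(a)$. Fix a background $(N,\d^*,w,\Sigma)$ for the set $\{(x,n,m):G(x)(n)=m\}$. For an iterate $M$ of $N$, write $M|\eta=(V^M_\eta,\in,w^M\cap V^M_\eta)$.

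If $\eta$ is at most the Woodin cardinal of $M$, then every collapse extension $M[g]$ as in Theorem \ref{backgrounds}(2) computes $C_D(M|\eta)$. The result does not depend on $g$. Hence $C_D(M|\eta)\in M$, and the function $\eta\mapsto C_D(M|\eta)$ belongs to $M$ and is preserved by iteration maps.

Let $\d\leq\d^*$ be least such that $N|\d$ is $D$-Woodin. Let $\k_0={\rm cf}^N(\d)$ if $\d$ is singular in $N$, and let $\k_0=0$ otherwise. Apply Lemma \ref{sparse} to $N|\d$ and $\k_0$ to get $\F$. All trees on $N$ and its iterates will use the images of $\F$. By the choice of $\k_0$, their maps are continuous at $\d$, so they can be viewed as trees on $N|\d$ and its iterates.

A tree $\U$ of limit length on an iterate $M$, with $c$ the branch chosen by $\Sigma$, is \emph{short} if $\d(\U)<i^\U_c(\d^M)$. Otherwise it is \emph{maximal}. No extender can be used after a maximal stage.

\begin{lemma}\label{short}
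Uniformly in $M|\d^M$ and a countable tree $\U$ by $\Sigma$, the model $D$ can decide whether $\U$ is short, and if it is, compute the branch chosen by $\Sigma$.
\end{lemma}

\begin{proof}
By the minimality of $\d$, $\U$ is short if and only if $\cop(\U)$ is not $D$-Woodin. In that case the model of the correct branch is wellfounded and includes $C_D(\cop(\U))$. No second cofinal branch has this property, since $\d(\U)$ is Woodin with respect to all sets common to the models of two distinct cofinal branches (\cite{MS}).
\end{proof}

Let $\I$ be as in Section 1. For $\S\in\I$, let $\S^-$ be $\S$ with its last branch removed if that branch is chosen at a maximal stage, and let $\S^-=\S$ otherwise. Put $P^\S=(M^\S|\d^{M^\S},\F^{M^\S})$. This structure is determined by $\S^-$. If $\X$ is an inflation of $\S$, then $f(\a)$ and $p_\a$ are computed from $\S^-$ and $\X\rest(\a+1)$. Indeed, if the last branch of $\S$ is ever needed, it is given by the earlier values of $f$.

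By Theorem \ref{inffacts}, $(\I,\leq)$ is countably directed. Let $M_\infty$ be its direct limit, with maps $\pi_{\S,\infty}$, and let $P_\infty=\pi_{\S,\infty}(P^\S)$. For $b\in\rge(\pi_{\S,\infty})$, write $b^\S=\pi_{\S,\infty}^{-1}(b)$.

For a Turing degree $x$, let $\S_x$ be the comparison inflation of all $\S\in\I$ such that $\S^-$ has a code recursive in $x$. Each $\S\in\I$ satisfies $\S\leq\S_x$ on a cone of $x$. By Lemma \ref{short}, the set $\{\S^-:\S\in\I\}$ and the function $x\mapsto\S_x^-$ belong to $D$.

\begin{theorem}\label{universal}
There is a tree $\T_\infty\in D$ on $N$, of length $\theta$, with the following properties. Let $P$ be $\cop(\T_\infty)$ with its predicates $w^P$ and $\F^P$.
\begin{enumerate}
\item $\T_\infty$ is an inflation of every $\S\in\I$, and each of its extenders is an $\S$-copy for some $\S\in\I$.
\item $P$ is the rank initial segment of $P_\infty$ of height $\theta$.
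\item A single function in $D$ sends $(\S^-,b)$ to $b^\S$ whenever $\S\in\I$ and $b\in P\cap\rge(\pi_{\S,\infty})$.
\item $P\prec P_\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
In $V$, build a tree by using at each stage the shortest extender that is pending for some $\S\in\I$. We maintain that all countable elementary hulls of the tree are by $\Sigma$.

Suppose we have reached a tree $\T$ of limit length $\l<\theta$. Fix a normal fine measure on $\wp_{\omega_1}(\l)$, and let $\T_\sigma$ be the hull given by $\sigma$. Put $\a\in c$ if for almost all $\sigma$, the collapse of $\a$ lies on $\Sigma(\T_\sigma)$. By normality, $c\cap\sigma$ collapses to $\Sigma(\T_\sigma)$ for almost all $\sigma$. By hull condensation, $c$ is the unique cofinal branch such that all countable hulls of $\T^\frown c$ are by $\Sigma$. We continue with $c$.

Let $\T$ be any stage of the construction, and let $X$ be a countable elementary submodel of a large $V_\zeta$ containing everything relevant. The collapse of $\T$ is an initial segment of the comparison inflation of $\I\cap X$. By Theorem \ref{inffacts}(2), the last model of that inflation is the collapse of $M_\infty$. By elementarity, $\T$ is an iteration tree and an inflation of every $\S\in\I$, and $M^\T_\a$ agrees with $M_\infty$ below $\lh(E^\T_\a)$. Lemma \ref{local} transfers in the same way, and gives:
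\begin{enumerate}
\item[($\dagger$)] If $b\in\rge(\pi_{\S,\infty})$ and $\a$ is least such that ${\rm rank}(b)<\lh(E^\T_\a)$, then $b^\S=p_\a^{-1}(b)$.
\end{enumerate}

\begin{claim}
The construction does not stop before stage $\theta$.
\end{claim}

\begin{proof}
Otherwise its final tree $\T$ is coded by a bounded subset of $\theta$, so $\T\in D$. Nothing is pending at the last node of $\T$. Hence the last branch of each $\S\in\I$ is computed from $\S^-$ and $\T$. So $\I\in D$.

Fix a real $x$ coding $N$ such that $\I$ is ordinal definable in $D$ from $Z$ and $x$. In $\HOD^D_{Z,x}$, perform the genericity iteration for $x$, using the extender algebra of $N|\d$ given by $\F$. It ends with some $\S\in\I$ that is countable in $\HOD^D_{Z,x}$.

Let $\eta$ be the height of $P^\S$, and let $H=\HOD^D_Z[M^\S|\eta]$. The subsets of $M^\S|\eta$ in $H$ belong to $C_D(M^\S|\eta)\subseteq M^\S$. So $V^H_\eta=V^{M^\S}_\eta$, and $\eta$ is Woodin in $H$. Therefore $x$ is generic over $H$ for an $\eta$-c.c.\ forcing, and $\eta$ is uncountable in $H[x]$. But $H[x]$ contains all reals of $\HOD^D_{Z,x}$ by Theorem \ref{adfacts}(2), a contradiction.
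\end{proof}

Let $\T_\infty$ consist of the first $\theta$ stages. Its models have size less than $\theta$, so $\d(\T_\infty)=\theta$. This gives clauses 1 and 2.

At each limit stage below $\theta$ the tree continues, so its countable hulls are short. The chosen branch is a bounded subset of $\theta$, so it belongs to $D$, and $D$ identifies it by Lemma \ref{short}. The successor steps use only the trees $\S^-$. Hence $D$ can carry out the whole recursion, and $\T_\infty\in D$. Clause 3 now follows from ($\dagger$).

For clause 4, it is enough to show that $\zeta<\theta$ whenever the ordinal $\zeta$ is definable over $P_\infty$ from some $b\in P$. On a cone of $x$, $\zeta^{\S_x}$ is defined over $P^{\S_x}$ from $b^{\S_x}$ by the same formula. So by clause 3, the function $x\mapsto\zeta^{\S_x}$ on that cone belongs to $D$.

If $\S_x\leq\S_y$, then Lemma \ref{local} computes $\pi_{\S_x,\S_y}\rest\zeta^{\S_x}$ from $\S_x^-$, $\S_y^-$ and $\zeta^{\S_y}$. Thus $D$ can order the pairs $(x,a)$ with $a<\zeta^{\S_x}$ by comparing $\pi_{\S_x,\S_y}(a)$ on a cone of $y$. This is a prewellorder of length $\zeta$ on a surjective image of $\bR$. Hence $\zeta<\theta$.
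\end{proof}

\section{Representing the backgrounded construction}\label{coding}

For $\S\in\I$, let $\K^\S$ be the output of the $(w,\F)$-construction of $P^\S$, and let $\Lambda^\S$ be its induced strategy. Then $(\K^\S,\Lambda^\S)$ is a plain pair. Let $\K$ be the output of the construction of $P$. By Theorem \ref{universal}(4), $\K$ is an initial segment of $\pi_{\S,\infty}(\K^\S)$. In this section we find a representation of $\K$ in $D$.

Suppose $(\P,\Lambda)$ is plain and $a\in\P$. Let ${\rm val}(\P,\Lambda,a)$ be the pair consisting of the mouse rank of $(\P,\Lambda)$ and the image of $a$ in $\M_\infty(\P,\Lambda)$. These \emph{values} are preserved by nondropping iterations. They are wellordered lexicographically, so we identify them with ordinals. Let $R$ hold between two values when their mouse ranks agree and the first image is an element of the second.

Every $Code(\Lambda)$ is Wadge reducible to $A$, so the triples $(\P,\Lambda,a)$ are coded by reals. Let $\varphi(x)$ be the value of the triple coded by $x$; reals that code nothing get a default value. The relations $\varphi(x)=\varphi(y)$ and $\varphi(x)\,R\,\varphi(y)$ can be expressed by quantifying over common countable iterates. So they are projective in $A$, and hence Suslin, co-Suslin in $D$. Fix in $D$ a background $(N_0,\d_0,w_0,\Sigma_0)$ for their join.

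\begin{lemma}\label{names}
There is a function $y\mapsto(\V_y,r_y,k_y)$ in $D$, defined on the Turing degrees, with the following properties. $\V_y$ is a countable tree on $N_0$ with a last model $M_y$, and $r_y\in M_y$. The function $k_y$ maps $\{\varphi(x):x\leq_Ty\}$ into $M_y$, and $\xi\,R\,\zeta$ holds if and only if $(k_y(\xi),k_y(\zeta))\in r_y$.
\end{lemma}

\begin{proof}
Let $\V_y$ be the genericity iteration that makes each real recursive in $y$ generic, using extenders as in Lemma \ref{sparse}. Consider pairs $(p,\dot x)\in M_y$ consisting of a condition and a nice name for a real, for the collapse of the Woodin cardinal of $M_y$. Say that $(p,\dot x)$ \emph{names} $\xi$ if $\varphi(\dot x_g)=\xi$ for comeager many generics $g$ containing $p$.

Let $x\leq_Ty$, and write $x=\dot x_g$ with $g$ generic over $M_y$. Under ${\sf AD}$ all sets have the Baire property, and wellordered unions of meager sets are meager. So the set of $p$ such that $(p,\dot x)$ names an ordinal is dense. For such $p$,
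\[ (p,p)\Vdash\varphi(\dot x_{\rm left})=\varphi(\dot x_{\rm right}). \]
This statement is expressible in $M_y$ by Theorem \ref{backgrounds}(2), so it holds for some $p\in g$. Then $\varphi(\dot x_{g'})=\varphi(x)$ for every $g'$ that contains $p$ and is generic over $M_y[g]$. So $(p,\dot x)$ names $\varphi(x)$.

Let $k_y(\xi)$ be the least pair naming $\xi$, in the image of a fixed wellorder of $N_0$. Let $r_y$ consist of all $((p,\dot x),(q,\dot u))$ such that $(p,q)$ forces $\varphi(\dot x_{\rm left})\,R\,\varphi(\dot u_{\rm right})$. These are as required.
\end{proof}

The model $D$ contains each strategy $\Lambda^\S$, but it need not contain the function $\S^-\mapsto\Lambda^\S$. The next lemma shows that it has as much of this function as we need.

\begin{lemma}\label{values}
There is $h\in D$ such that for all $\S\in\I$ and $b\in\K\cap\rge(\pi_{\S,\infty})$,
\[ h(\S^-,b)={\rm val}(\K^\S,\Lambda^\S,b^\S). \]
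\end{lemma}

\begin{proof}
Fix $\S$ and $b$. Let $y$ be a real that computes $\K^\S$ and a reduction of $Code(\Lambda^\S)$ to $A$. Take any $A$-background in $D$ containing $y$. Let $(\R,\Omega)$ be the level to which $(\K^\S,\Lambda^\S)$ iterates, let $\T$ be the tree, and let $\U$ be its lift to $M^\S$. Then
\[ {\rm val}(\K^\S,\Lambda^\S,b^\S)={\rm val}(\R,\Omega,i^\T(b^\S)). \]
We describe a procedure in $D$ that computes $\R$ and $i^\T(b^\S)$ from $\S^-$, $b$, $\T_\infty$ and this background. We can then let $h(\S^-,b)$ be the value that the procedure returns for all backgrounds containing $y$, on a cone of $y$.\\

\textbf{Finding $\R$.} Compare $\K^\S$ with each level $\R'$ in turn. By Lemma \ref{short}, $D$ can follow the comparison as long as the lift is short.

Suppose the lift is maximal at stage $\l$. The critical points along its last branch are cofinal in the image of $\d$. By (L2), $\psi_\l$ then maps the ordinals of the common part cofinally into the image of $\d$. By (L1), the branch does not drop, and its model is the common part. The common part is an initial segment of $\R'$, so $\K^\S$ does not iterate strictly past $\R'$.

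Hence $\R$ is the first level for which the comparison either reaches a maximal lift, or ends with that level and without a drop. In the second case $D$ knows all of $\T$, and we are done. So assume that $\U$ is maximal. Then $D$ knows $\T$ and $\U$ except for their common last branch $c$.\\

\textbf{Finding $i^\U(\rho)$, where $\rho={\rm rank}(b^\S)$.} Let $\W=W(\S,\U)$ and $\sigma$ be as in Theorem \ref{inffacts}(3). We recall their construction. It produces trees $\W_\gamma=W(\S,\U\rest(\gamma+1))$, maps $\sigma_\gamma:M^\U_\gamma\to M^{\W_\gamma}$ and extenders $F_\gamma=\sigma_\gamma(E^\U_\gamma)$. The tree $\W_{\gamma+1}$ consists of the shortest initial segment of $\W_\gamma$ whose last model contains $F_\gamma$, then $F_\gamma$, and then a copy of a tail of $\W_\nu$, where $\nu$ is the $\U$-predecessor of $\gamma+1$. At limits one takes direct limits along the branches of $\U$.

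If $\S^-\neq\S$, then the last branch of $\S$ is only ever copied to the last branch of $\W_\gamma$. Every element of $P^{\W_\gamma}$ already appears in an earlier model of $\W_\gamma$, and on such elements the copy maps are given by those at earlier nodes. So $\W_\gamma^-$, and $\sigma_\gamma$ below the image of $\d$, are computed from $\S^-$ and $\U\rest(\gamma+1)$.

The tree $\W$ agrees with $\W_{\gamma+1}$ through the use of $F_\gamma$, and $\sigma$ agrees with $\sigma_\gamma$ below $\lh(E^\U_\gamma)$. Since $\U$ is maximal and all our maps are continuous at $\d$, the lengths of the $F_\gamma$ are cofinal in the height of $P^\W$. So $\W^-$ and $\sigma\rest\d(\U)$ are computed without using $c$.

Now $\sigma(i^\U(b^\S))=\pi_{\S,\W}(b^\S)=b^\W$, and $D$ computes $b^\W$ from $\W^-$ and $b$ by Theorem \ref{universal}(3). So $D$ computes $\rho^*=i^\U(\rho)=\sigma^{-1}({\rm rank}(b^\W))$.\\

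\textbf{Finding $i^\T(b^\S)$.} Let $\b\in c$ be least such that the next extender on $c$ has critical point above $i^\U_{0,\b}(\rho)$. Then $i^\U_{0,\b}(\rho)=\rho^*$, and $\rho^*<\lh(E^\U_\b)$ by normality. Each extender on $[0,\b]_\U$ moves the current image of $\rho$ past its own length. So every extender used before stage $\b$ has length at most $\rho^*$.

Thus $\b$ is the least node with $\rho^*<\lh(E^\U_\b)$, and $D$ can find it. By (L1) and (L2), the extenders of $\T$ on $c$ after $\b$ have critical points above $i^\T(\rho)$. Hence $i^\T(b^\S)=i^\T_{0,\b}(b^\S)$.
\end{proof}

\begin{theorem}\label{rep}
$D$ contains a representation of $\K$ whose tree is on $N_0$.
\end{theorem}

\begin{proof}
Work in $D$. Let $\mu$ be the product of two copies of the Martin measure, so that ``almost all $(x,y)$'' means ``for a cone of $x$, for a cone of $y$''. Let $(\V,r)$ be the $\mu$-ultraproduct of the $(\V_y,r_y)$. The structures involved are uniformly wellordered, $\mu$ is countably complete, and $N_0$ is countable. So $\V$ is an iteration tree on $N_0$, and $r$ belongs to its last model. For $b\in\K$, set
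\[ e(b)=\big[(x,y)\mapsto k_y(h(\S_x^-,b))\big]_\mu. \]
Given $a,b\in\K$, on a cone of $x$ both lie in $\rge(\pi_{\S_x,\infty})$. For such $x$, Lemma \ref{values} shows that $a\in b$ if and only if $h(\S_x^-,a)\,R\,h(\S_x^-,b)$. By Lemma \ref{names}, $a\in b$ if and only if $(e(a),e(b))\in r$.
\end{proof}

\section{Superstrong and subcompact cardinals}\label{large}

Fix a real $z$ coding $N_0$ and $N$ such that $H=\HOD^D_{Z,z}$ contains $\T_\infty$ and the representation of Theorem \ref{rep}. In $H$, fix a large $\chi$, a club $C\subseteq\theta$, and a continuous chain $(X_\a:\a\in C)$ of elementary submodels of $H_\chi$. We require that each $X_\a$ contains $P$ and the representation, that $X_\a\cap\theta=\a$, and that $|X_\a|=|\a|$.

Let $N_\a$ be the transitive collapse of $X_\a$, and let $\tau_{\a,\b}:N_\a\to N_\b$ be the natural map. For $\a\in C$, the part of $P$ below rank $\a$ is elementary in $P$. By Corollary \ref{full},
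\begin{equation}\label{eqfull}
\wp(\a)\cap\K\subseteq N_\a\quad\text{for all }\a\in C.
\end{equation}
In particular, each $\a\in C$ is regular in $\K$.

The next lemma is a standard consequence of maximality (compare \cite{ESC}). Since $P$ is elementarily equivalent to each $P^\S$, its construction is good.

\begin{lemma}\label{added}
Work in $P$. Suppose $E\in\F$, $\eta\in C$, and $\k=\cp(E)<\l<\eta<\lh(E)$. Suppose $i_E(\K)|\eta=\K|\eta$, and $\l$ is closed under $i_E(g)$ for every $g:\k\to\k$ in $\K$. Then $\l$ is a cardinal of $\K$, and $F=E\rest\l\cap\K$ is on the sequence of $\K$, with $i_F(\k)=\l$.
\end{lemma}

\begin{proof}
We use induction on $\l$. The closure of $\l$ implies that $i_F(\k)=\l$ and that $\l$ is a limit of cardinals of $\K$. The factor map $k:Ult(\K,F)\to i_E(\K)$ has critical point $\l$. Each $\Q\lhd Ult(\K,F)$ that projects to $\l$ is the collapse of a hull of $k(\Q)$, so $\Q\lhd\K$ by condensation. Let $\gamma=(\l^+)^{Ult(\K,F)}$, and let $\M$ be the passive level of $\K$ of height $\gamma$. We have shown that $F$ coheres with $\M$.

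By the induction hypothesis, every whole proper initial segment of $F$ is on the sequence of $\K|\l$. So $(\M,F)$ is a premouse.

Because $\l$ is a cardinal of $\K$, the levels $\Q\lhd\M$ projecting to $\l$ are stages of the construction, after which nothing projects below $\l$. Thus $\M$ is produced at the supremum $\nu$ of these stages. Since $\eta\in C$, we have $\nu<\eta$, and all certificates used before $\nu$ are shorter than $\eta$. So $E$ certifies $F$, and the construction forms $(\M,F)$ at stage $\nu$. This premouse is $\Sigma_1$-generated by $\l$, and neither it nor any later level projects below $\l$. Therefore it is sound and is an initial segment of $\K$.
\end{proof}

\begin{theorem}\label{superstrong}
There are $\k<\l$ in $C$ and an extender $F$ on the sequence of $\K$ such that $\cp(F)=\k$ and $i_F(Y)=\tau_{\k,\l}(Y)$ for all $Y\in\wp(\k)\cap\K$. In particular, $\k$ is superstrong in $\K$.
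\end{theorem}

\begin{proof}
Code $\T_\infty$, $\K$, $C$ and the system $(N_\a,\tau_{\a,\b})$ by a subset of $\theta$ in $D$. Do this so that on a club, which we also code, initial segments of the set code the corresponding initial segments of these objects. Let $\k$ be given by Theorem \ref{adfacts}(3), applied in $D$ to this set.

Pick $\l<\eta<\eta^*$ in $C$ above $\k$ with $\d(\T_\infty\rest\eta^*)=\eta^*$. Let $j$ be an ultrapower map with critical point $\k$ and $j(\k)>\eta^*$ that preserves all the coded objects past $\eta^*$. Then $\k$ is a limit point of $C$.

Let $Y\in\wp(\k)\cap\K$. By (\ref{eqfull}), $Y=\tau_{\a,\k}(Y')$ for some $\a\in C\cap\k$ and $Y'\in N_\a$. Since $j(Y')=Y'$ and the image of the system agrees with the system past $\l$,
\begin{equation}\label{eqj}
j(Y)\cap\l=\tau_{\a,\l}(Y')=\tau_{\k,\l}(Y).
\end{equation}
In particular, $\l$ is closed under $j(g)$ for every $g:\k\to\k$ in $\K$.

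It remains to find an extender of $\F^P$ that agrees with $j$. Let $\X=j(\T_\infty\rest(\k+1))$, so that $\X\rest\eta^*=\T_\infty\rest\eta^*$. As in the proof of the comparison lemma, $\k<_\X j(\k)$ and
\[ i^\X_{\k,j(\k)}=j\rest M^{\T_\infty}_\k. \]
Let $\xi+1$ be the successor of $\k$ on the branch to $j(\k)$, and let $E^*=E^\X_\xi$. Then $\cp(E^*)=\k$, and $E^*$ is the extender of length $\lh(E^*)$ derived from $j$ on $\wp(\k)\cap P$.

\begin{claim}
$\xi\geq\eta^*$.
\end{claim}

\begin{proof}
Otherwise $E^*$ is the extender used at $\xi$ in $\T_\infty$, so it is an $\S$-copy for some $\S\in\I$. Since $\S$ is countable, $j(\S)=\S$. So $\X$ is an inflation of $\S$, and its function $f$ agrees below $\eta^*$ with the one for $\T_\infty$. As $f(\k)$ is a countable ordinal,
\[ f(j(\k))=j(f(\k))=f(\k). \]
But $E^*$ is an $\S$-copy, so $f(\k)<_\S f(\xi+1)\leq_\S f(j(\k))$. This is a contradiction.
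\end{proof}

Hence $\lh(E^*)\geq\eta^*$, and $M^\X_\xi$ agrees with $P$ below $\eta^*$. Lemma \ref{sparse}(2), applied in $M^\X_\xi$, gives $E\in\F^P$ properly extending $E^*\rest\eta$. Then $i_E(Y)\cap\eta=j(Y)\cap\eta$ for all $Y\in\wp(\k)\cap P$. So $E$ satisfies the hypotheses of Lemma \ref{added}. That lemma and (\ref{eqj}) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Work in $H$. Consider the sound premice $\Q$ that extend $\K$ and project to $\theta$, and have the property that for club many $\a<\theta$, the hull of $\Q$ over $\a$ collapses to an initial segment of $\K$. Let $\K^+$ be their union. For $\a\in C$, put $\K_\a=\K|(\a^+)^\K$.

We claim that the collapse of $X_\a$ sends $\K^+$ to $\K_\a$. If $\Q\in X_\a$ is one of these premice, then its collapse is an initial segment of $\K$ projecting to $\a$. Conversely, suppose $\Q\lhd\K$ projects to $\a$. By condensation, $\K$ contains a club of $\b<\a$ such that the hull of $\Q$ over $\b$ collapses to an initial segment of $\K|\a$. By (\ref{eqfull}), both $\Q$ and this club are in $N_\a$. This proves the claim.

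So $\K^+$ is a premouse with largest cardinal $\theta$. The collapse of $L_\chi[\K^+]$ is a level of $L[\K_\a]$, and it belongs to $\K$. Hence $L[\K^+]$ has no subsets of $\theta$ beyond those in $\K^+$.

We claim that $\theta$ is subcompact in $L[\K^+]$. Otherwise let $B$ be the least counterexample. It belongs to every $X_\a$; let $B_\a$ be its collapse. Take $\k$, $\l$ and $F$ from Theorem \ref{superstrong}. The map
\[ \tau_{\k,\l}\rest\K_\k:(\K_\k,B_\k)\to(\K_\l,B_\l) \]
is elementary and has critical point $\k$. It is computed from $F$, so it belongs to $\K_\l$. Also $B_\k\in\K|\l$. So in $N_\l$, the set $B_\l$ is not a counterexample, a contradiction.

Collapsing $X_\l$, we find $\zeta<\theta$ such that $L_\zeta[\K_\l]$ satisfies $\ZFC-{\sf Powerset}$ and has $\l$ as a subcompact cardinal. If no extender of $\K$ is indexed in $((\l^+)^\K,\zeta]$, then this model is an initial segment of $\K$. Otherwise let $F'$ be the first such extender. Then $\K|\l(F')$ is a shorter level of $L[\K_\l]$ that satisfies $\ZFC$, and $\l$ is subcompact in it.

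In either case, some initial segment of $\K$ has a subcompact cardinal. By elementarity, the same holds for $\K^\S$, for any $\S\in\I$. That initial segment, with the strategy it inherits from $\Lambda^\S$, is the required pure extender pair.
\end{proof}

\section{Concluding remarks}\label{remarks}

The failure of $\LEC$ was used only to place the strategies of all pure extender pairs below the single set $A$. This is what allows $N_0$ to be chosen inside $D$, although $N$ is stronger than $D$. The proof does not decide whether ${\sf Direct\ Limit\ Independence}$ or ${\sf Bounded\ Direct\ Limits}$ holds for other pointclasses.

We have not proved $\LEC$ from $\ADp+\NLE$ when $\NLE$ is read as permitting all short extender mice. To reach a long extender by the present method one would need two further results: the analogue of (\ref{eqfull}) for subsets of $(\a^+)^\K$, and the iterability of the resulting long extender premouse. We leave both open.

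\end{document}
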